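# Asymptotically optimal scheduling of many-server systems with general service times

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the limit of the optimal cost of nonpreemptive scheduling for multiclass, multi-pool queueing systems in the Halfin–Whitt regime, and we construct asymptotically optimal policies. Service times have arbitrary distributions with finite mean. The compatibility graph is arbitrary, subject only to the standard heavy traffic condition. Costs are convex, and the optimum is taken over all nonanticipating policies. The result holds for discounted cost, and also for long-run average cost when all classes abandon and service times are nonarithmetic. The limit is a state-constrained control problem for a Gaussian Volterra equation. For discounted cost we characterize it by duality, which for a single pool gives an index rule.

## 1. Introduction

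Several classes of customers share several large pools of servers, which are staffed at the square-root level of Halfin and Whitt [14]. What is the least achievable cost, and which policies achieve it?

**Previous results.** The control theory of this regime has been developed for exponential service times.

- For one pool, Harrison and Zeevi [17] studied the diffusion control problem. Atar, Mandelbaum and Reiman [7] proved asymptotic optimality.
- Atar [5] treated discounted cost for trees in which every activity is basic. His lower bound is for jointly work-conserving policies. For unbounded costs he needs either rates that depend only on the class or only on the pool, or a tree of diameter at most three. In both cases abandonment is also restricted.
- Explicit optimal policies are known for special rate structures [11, 13].
- Long-run average cost was treated for preemptive Markovian systems, with one pool in [2] and on trees of basic activities in [3].
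- With nonbasic activities, Atar, Mandelbaum and Shaikhet [8] showed that all queues can sometimes be kept empty over bounded time intervals. They left cost minimization open. Ata and Kaşıkaralar [4] recently derived the preemptive diffusion problem for general graphs formally and solved it numerically.

For non-exponential service there are limit theorems under fixed disciplines [22, 23, 18], steady-state results for the single-class queue [12, 1], and optimality results at fluid scale [6]. To my knowledge, the optimal scheduling problem at diffusion scale with class-dependent general service times has remained open, even for one pool.

**New results.**

- Theorem 1 solves the nonpreemptive problem for general service distributions and general graphs, over all policies.
- Theorem 2 gives a dual characterization of the limit, which takes the place of the HJB equation.
- Theorem 3 returns to the central question of [5], whether preemption matters. With exponential service and all activities basic it does not, whatever the rates. With a nonbasic activity it can, as Mandelbaum and Reiman predicted in [5, Example 1].

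**Scope.** We assume convex costs and exponential patience, whereas [5] allows some nonconvex costs. For average cost we require every class to abandon, whereas [3] needs only one such class. Our policies are built from near-optimal controls of the limit problem and are not given in closed form.

**Method.** The proof has three parts.

1. Over an infinite horizon, the static heavy traffic condition forces every policy of bounded cost to follow the static fluid allocation (Section 4).
2. From its own observations, the scheduler can compute an exactly Gaussian sequence that approximates its noise. Controls can then be moved in both directions between the queue and the limit, with no tightness of the controls (Section 5).
3. Admitting customers at metered rates, with a common pause, gives error bounds valid for all time on every graph (Section 7).

The description of the service noise follows [19, 23]. Couplings that respect time are familiar from causal transport [9], and discrete review with safety stocks goes back to [15]. Convergence of values without an explicit solution was proved for conventional heavy traffic in [10].

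## 2. Model and results

### 2.1 The queueing system

Let $\mathcal I$ be a finite set of classes, $\mathcal J$ a finite set of pools, and $\mathcal E\subset\mathcal I\times\mathcal J$ the set of activities. For $a=(i,j)$ write $a\sim i$ and $a\sim j$. Fix $p\ge1$ and $q>\max(p,2)$. The $n$th system has the following mutually independent primitives.

- Pool $j$ has $n\nu_j+\sqrt n\,\hat\nu_j+o(\sqrt n)$ servers, where $\nu_j>0$.
- Class $i$ arrives according to $A_i^n(t)=A_i(\lambda_i^nt)$, where $\lambda_i^n=n\lambda_i+\sqrt n\,\hat\lambda_i+o(\sqrt n)$ and $\lambda_i>0$. The renewal process $A_i$ has positive interarrival times with mean 1, variance $\sigma_i^2$ and finite $q$th moment.
- Each waiting class-$i$ customer abandons at rate $\theta_i\ge0$.
- The $k$th service started in activity $a$ lasts $v_{a,k}$. These times are i.i.d., with an arbitrary distribution $G_a$ on $(0,\infty)$ of finite mean $m_a$. Put $\bar G_a=1-G_a$.
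- As in [23], the customers initially in activity $a$ have i.i.d. residual times with tail $\bar G_a^0(t)=m_a^{-1}\int_t^\infty\bar G_a$.

We assume the heavy traffic condition of [16, 5], in the following equivalent form.

**(HT)** The system $\beta\ge0$, $\sum_{a\sim i}\beta_a=\lambda_i$, $\sum_{a\sim j}m_a\beta_a\le\nu_j$ has exactly one solution $\beta$. This solution satisfies every pool constraint with equality.

Activity $a$ is *basic* if $\beta_a>0$.

A *policy* decides when to start which customers in which activities. It may use everything observed so far and an independent random seed. It may leave servers idle, but it may not interrupt a service.

Let $\mathcal H_t$ be the history of arrivals, abandonments, starts and completions in $[0,t]$. Let $\tau_{a,k}$ be the $k$th starting time in activity $a$, and let $B_a^n(t)$ count the starts in $[0,t]$. Independence of the primitives gives two standard facts.

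**(N1)** $v_{a,k}$ is independent of $(\tau_{a,1},\dots,\tau_{a,k},v_{a,1},\dots,v_{a,k-1})$.

**(N2)** Given $\mathcal H_t$ and the seed, the durations of the services in progress are independent. Each has its original law, conditioned to exceed the elapsed time. They are independent of the future arrivals, whose conditional law depends only on the past arrivals.

The state is $X^n=(Y^n,Z^n,\Psi^n)$. Here $\sqrt n\,Y_i^n$ customers of class $i$ are waiting, $\sqrt n\,Z_j^n$ servers of pool $j$ are idle, and $n\beta_am_a+\sqrt n\,\Psi_a^n$ customers are in activity $a$. The state lies in the cone
$$\mathcal C=\{(y,z,\psi):y\ge0,\ z\ge0\}.$$
The initial states are deterministic and converge to $x^0=(y^0,z^0,\psi^0)$.

The running cost $L$ is convex on the whole space. For some $c,C>0$ it satisfies
$$0\le L(x)\le C(1+|x|^p),\qquad L(y,z,\psi)\ge c|y|-C\ \text{ on }\mathcal C .$$
This covers linear and convex power holding costs, together with abandonment and idleness costs.

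We treat two criteria at once. For a process $f$, define $\langle f\rangle$ as follows.

**(D) Discounted cost.** $\langle f\rangle=\gamma\int_0^\infty e^{-\gamma t}\,\mathbb Ef(t)\,dt$, where $\gamma>0$.

**(A) Average cost.** $\langle f\rangle=\limsup_{T\to\infty}T^{-1}\int_0^T\mathbb Ef(t)\,dt$. In this case we put $\gamma=0$. We assume that all $\theta_i>0$, and that no basic $G_a$ is concentrated on the multiples of one number.

Let $V^n=\inf\langle L(X^n)\rangle$, where the infimum is over all policies.

### 2.2 The limit problem

Paths vanish at negative times. Let $f^*(t)$ be the supremum of $|f|$ on $[t-1,t]$, and let $\operatorname{osc}f(t)$ be the oscillation of $f$ there. Put
$$\|f\|_\varrho=\langle|f|^\varrho\rangle^{1/\varrho}\quad(\varrho\ge1),\qquad \|f\|=\|f\|_p,\qquad\|f\|_0=\langle|f|\wedge1\rangle .$$
Call $f$ *tame* if $\|(|f|-M)^+\|\to0$ as $M\to\infty$. This holds whenever $\|f\|_q<\infty$. In case (D) it simply means $\|f\|<\infty$.

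Let $\bar F_i(t)=e^{-\theta_it}$. For $\phi=\bar F_i$ or $\phi=\bar G_a$, define
$$\phi*df(t)=f(t)+\int_{(0,t]}f(t-s)\,d\phi(s).$$
This equals $\int_{[0,t]}\phi(t-s)\,df(s)$ when $f$ has locally bounded variation. Define the matrix kernel $K$ by
$$(K*db)_i=-\sum_{a\sim i}\bar F_i*db_a,\qquad (K*db)_j=-\sum_{a\sim j}\bar G_a*db_a,\qquad (K*db)_a=\bar G_a*db_a .$$
We write $K*u$ when $db=u\,dt$.

The noise consists of the following independent Gaussian objects.

- $\hat A_i$ is a Brownian motion with drift $\hat\lambda_i$ and variance parameter $\lambda_i\sigma_i^2$.
- $\xi_a^0$ is centered, with covariance $\beta_am_a[\bar G_a^0(s\vee t)-\bar G_a^0(s)\bar G_a^0(t)]$.
- $\mathbb W_a(f)$ is a centered field, indexed by bounded Borel functions $f(s,v)$ that vanish for large $s$. Its covariance is $\beta_a\int_0^\infty\operatorname{Cov}(f(s,v),f'(s,v))\,ds$, where $v$ has law $G_a$.

Here $s$ represents a starting time and $v$ a duration. Put $f_t(s,v)=1\{s\le t<s+v\}$ and $\xi_a(t)=\mathbb W_a(f_t)$. The increments of $\xi_a$ and $\xi_a^0$ over an interval of length $h$ have variance at most $\beta_ah$, so we may take continuous versions. The uncontrolled state $\zeta$ is
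$$\zeta_i=y_i^0\bar F_i+\bar F_i*d\hat A_i,\qquad \zeta_a=\psi_a^0\bar G_a^0+\xi_a^0+\xi_a,\qquad\zeta_j=\hat\nu_j-\sum_{a\sim j}\zeta_a. \tag{1}$$

Say that $f$ is *observable at $t$* if it vanishes for $s>t$ and each $f(s,\cdot)$ is constant on $(t-s,\infty)$. Let $\mathcal F_t$ be generated by the null sets, by $\hat A$ and $\xi^0$ on $[0,t]$, and by the variables $\mathbb W_a(f)$ with $f$ observable at $t$. The controller thus sees the ages of the jobs in service, but not their remaining times.

An adapted càdlàg process $b=(b_a)$ is *admissible* if:

1. $b_a$ is nonnegative and nondecreasing for each nonbasic $a$;
2. $X=\zeta+K*db$ stays in $\mathcal C$;
3. $\operatorname{osc}b$ is tame.

Let $V=\inf\langle L(X)\rangle$, over admissible $b$.

### 2.3 Results

A *metered policy* is specified by a bounded nonanticipating process $u$, with $u_a\ge0$ for nonbasic $a$. Each activity has a meter that starts at zero and advances at speed $n\beta_a+\sqrt n\,u_a(t)$. A service is started whenever the meter reaches a new positive integer. All meters pause while some class has at most $|\mathcal E|$ waiting customers or some pool has at most $|\mathcal E|$ idle servers. The pause guarantees that every start is feasible.

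**Theorem 1.** *In both cases (D) and (A), $V<\infty$ and $\lim_nV^n=V$. For each $\varepsilon>0$, the metered policies of Section 7 can be chosen so that $\limsup_n\langle L(X^n)\rangle\le V+\varepsilon$. A diagonal sequence of them is therefore asymptotically optimal.*

In case (D), let $\mathbb H^\varrho$ be the space of progressive processes in $L^\varrho(\gamma e^{-\gamma t}dt\,d\mathbb P)$, and let $p'$ be conjugate to $p$. Put $L^\circ(\pi)=\sup_{x\in\mathcal C}(\pi\cdot x-L(x))$. Call $\pi\in\mathbb H^{p'}$ a *price system* if, for almost every $t$, the vector
$$\mathbb E\Big[\int_0^\infty e^{-\gamma s}K(s)^{\mathsf T}\pi(t+s)\,ds\,\Big|\,\mathcal F_t\Big]$$
has zero basic coordinates and nonnegative nonbasic coordinates.

**Theorem 2.** *Assume (D).*

*(a) $V=\max\langle\pi\cdot\zeta-L^\circ(\pi)\rangle$, where the maximum is over price systems.*

*(b) Suppose there is one pool $j$, no abandonment, and $L=\sum_ic_i|y_i|$ with $p=1$. Write $G_i$ for the class-$i$ service law, and put $\Xi=\sum_i\bar G_i*d\zeta_i-\zeta_j$. For a bounded progressive process $P$, define the indices*
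$$I_i(t)=c_i+\mathbb E\Big[\int_0^\infty e^{-\gamma s}P(t+s)\,dG_i(s)\,\Big|\,\mathcal F_t\Big].$$
*Then*
$$V=\max\{\langle P\,\Xi\rangle:\ 0\le P\le\min\nolimits_iI_i\}.$$
*For a maximizing $P$, every admissible control satisfies*
$$\langle L(X)\rangle-V=\Big\langle\sum_i(I_i-P)Y_i+PZ\Big\rangle .$$

In (b), $\Xi$ is the excess of demand over capacity if nobody waits, and $P$ is the price of a server. A control is optimal exactly when it idles only while $P=0$ and keeps customers waiting only in classes with $I_i=P$. These are classes of smallest index.

**Theorem 3.** *Suppose service is exponential. Let $V^n_{\rm pre}$ be the optimal cost when preemption is allowed. The following hold in both cases (D) and (A).*

*(a) If all activities are basic, then $V^n_{\rm pre}\to V$.*

*(b) In the system of Section 9, which has one nonbasic activity, $\limsup_nV^n_{\rm pre}<V$.*

## 3. Basic estimates

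Constants $C$ do not depend on $n$ or on the policy. The symbol $C_t$ denotes such a bound that is polynomial in $t$ in case (D) and constant in case (A). We write $|\cdot|_q$ for the norm of $L^q(\mathbb P)$.

**Kernels.** Let $\phi$ be $\bar F_i$ or $\bar G_a$, and let $T\in(0,\infty]$ have tail $\phi$. Then $\phi*df(t)$ is the average of $f(t)-f(t-T)$ over $T$. Hence
$$|\phi*df(t)|\le\sum_{k\ge0}\phi(k)\operatorname{osc}f(t-k). \tag{2}$$
In both cases $\sum_ke^{-\gamma k/\varrho}\phi(k)<\infty$. Minkowski's inequality, applied on $[0,T]$ before taking the limit in case (A), gives
$$\|\phi*df\|_\varrho\le2\|f\|_\varrho,\qquad\|(\phi*df)^*\|_\varrho\le C\|\operatorname{osc}f\|_\varrho . \tag{3}$$

Every class and every pool has a basic activity. So there are $\delta\in(0,1]$ and $\kappa>0$ such that, for every vector $\beta'\ge\beta/2$,
$$\text{each class and pool coordinate of }-K(s)\beta'\text{ is at least }\kappa1\{s\le\delta\}. \tag{4}$$

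**Convexity.** For $0<\varepsilon\le1$ we have $L((1-\varepsilon)R+e)\le L(R)+\varepsilon L(e/\varepsilon)$. Therefore
$$\langle L((1-\varepsilon)R+e)\rangle\le\langle L(R)\rangle+C\varepsilon(1+\|e\|/\varepsilon)^p. \tag{5}$$

**Smoothing.** For $h\le1/2$ and a state-valued path $f$, put $\mathsf Sf(t)=h^{-1}\int_{t-2h}^{t-h}f$ for $t\ge0$. In this formula only, $f$ is extended by $x^0$ to negative times. If $X=\tilde\zeta+K*db$, then
$$\mathsf SX=\mathsf S\tilde\zeta+K*u,\qquad u(t)=h^{-1}[b(t-h)-b(t-2h)]. \tag{6}$$
Smoothing preserves $\mathcal C$. By Jensen's inequality and direct estimation,
$$\langle L(\mathsf SX)\rangle\le\langle L(X)\rangle+Ch,\qquad\|(\mathsf Sf-\mathsf Sg)^*\|\le2h^{-1}\|f-g\|. \tag{7}$$

**The queue as a linear system.** Put
$$b_a^n(t)=n^{-1/2}(B_a^n(t)-n\beta_at),\qquad\hat A_i^n(t)=n^{-1/2}(A_i^n(t)-n\lambda_it),$$
$$\mathbb W_a^n(f)=n^{-1/2}\sum_k\Big[f(\tau_{a,k},v_{a,k})-\int f(\tau_{a,k},v)\,dG_a(v)\Big],\qquad\xi_a^n(t)=\mathbb W_a^n(f_t).$$
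Let $\sqrt n\,M_i^n$ be the compensated number of class-$i$ abandonments. Let $\sqrt n\,\xi_a^{0,n}$ be the centered number of initial customers still in activity $a$. Define $\zeta^n$ by (1), using $\hat A^n-M^n$, $\xi^{0,n}$, $\xi^n$, and the initial state and staffing of the $n$th system.

Counting customers, and using $m_a\bar G_a^0(t)+\int_0^t\bar G_a=m_a$, gives the exact identity
$$X^n=\zeta^n+K*db^n. \tag{8}$$
By (N1), $\mathbb W_a^n(f)$ is a sum of martingale differences. Their conditional variances add up to
$$n^{-1}\int\operatorname{Var}f(s,v)\,dB_a^n(s). \tag{9}$$

Call a process $f$ *regular* if
$$\Big|\sup_{s\le h}|f(t+s)-f(t)|\Big|_q\le C_t(h+1/n)^{1/2},\qquad t\ge0,\ h\le1.$$
For limit processes, the term $1/n$ is omitted.

**Lemma 1.** *(a) Under every policy, $\hat A^n$, $M^n$ and $\xi^{0,n}$ are regular, and*
$$|n^{-1}\operatorname{osc}B^n(t)|_q+|\zeta^n(t)|_q\le C_t.$$

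*(b) Under a metered policy with $|u|\le\sqrt n$, the process $\zeta^n$ is regular. So is $\zeta$. Consequently $\|(\zeta^n)^*\|_q+\|\zeta^*\|_q\le C$, and*
$$\|(\zeta-\mathsf S\zeta)^*\|_q+\limsup_n\|(\zeta^n-\mathsf S\zeta^n)^*\|_q\le Ch^{1/2-1/q}. \tag{10}$$

*Proof.* We use two standard inequalities.

- *Burkholder–Rosenthal.* A martingale with jumps at most $Cn^{-1/2}$ and predictable variation $\Sigma$ has maximal $q$th moment at most $C(\mathbb E\Sigma^{q/2}+n^{-q/2})$.
- *Móricz* [21]. If $\mathbb E|S_l-S_k|^q\le c|l-k|^{q/2}$ for all $k,l$, with $q>2$, then $\mathbb E\max_{k\le l}|S_k-S_0|^q\le Ccl^{q/2}$.

*Arrivals.* By [7, Lemma 2], $\mathbb E\sup_{s\le T}|A_i(s)-s|^q\le C(1+T)^{q/2}$. Let $D$ be the time from $t$ to the next renewal. Restarting at that renewal adds an error of at most $1+D\wedge T$. Now $(D\wedge T)^q\le T^{q/2}D^{q/2}$. Also $\sup_t\mathbb ED^{q/2}<\infty$ by [20], because $q/2+1\le q$. Thus $\hat A^n$ is regular.

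*Populations.* Consider the class-$i$ population in excess of the total number of servers. It is dominated by an infinite-server queue with the same arrivals and service rate $\theta_i$. Given the arrivals, that queue is a sum of independent Bernoulli variables, with mean at most $Cn+\bar F_i*dA_i^n(t)$. By (2), the population has $L^q$ norm at most $nC_t$. Adding the arrivals in a unit interval bounds both the largest queue and the number of starts in that interval. This gives the bound on $\operatorname{osc}B^n$. By Burkholder–Rosenthal, it also shows that $M^n$ is regular.

*Service noise.* By (9), the predictable variation for $\xi_a^n(t)$ is at most $n^{-1}\bar G_a*dB_a^n(t)$. So $|\xi_a^n(t)|_q\le C_t$ by (2). The other terms of $\zeta^n(t)$ are bounded using (2) and binomial moments.

*Regularity of the service noise.* Under a metered policy, $B_a^n(t)-B_a^n(s)\le Cn(t-s)+1$. The predictable variation for $\xi_a^n(t)-\xi_a^n(s)$ is then at most
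$$n^{-1}\int[B_a^n(t-v)-B_a^n(s-v)]\,dG_a(v)\le C(t-s)+1/n .$$
The two inequalities give regularity along any grid of mesh $1/n$. Moreover, $\sqrt n\,\xi_a^n(t)$ equals $\int B_a^n(t-v)\,dG_a(v)$ minus the nondecreasing count of completions. The first term increases by at most $C$ over a grid cell. So the oscillation of $\xi_a^n$ in a cell exceeds its absolute increment by at most $Cn^{-1/2}$, and $\xi_a^n$ is regular.

The same argument applies to $\xi_a^{0,n}$ under any policy, because $\bar G_a^0$ is Lipschitz. Regularity of $\zeta_i^n$ follows from $d\zeta_i^n=-\theta_i\zeta_i^n\,dt+d\hat A_i^n-dM_i^n$. For $\zeta$, use Gaussian moments and Móricz's inequality.

Finally, cover $[t-2,t]$ by $O(1/h)$ intervals of length $2h$, spaced $h$ apart. Summing $q$th moments gives (10). ∎

## 4. Policies of bounded cost follow the static allocation

Fix $\Delta>0$. *Cohort $r$* of activity $a$ consists of the services started in $[r\Delta,(r+1)\Delta)$. Let $Q^n_{a,r}$ be its size.

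**Lemma 2.** *If a sequence of policies satisfies $\sup_n\langle|Y^n|\rangle<\infty$, then for every $a$,*
$$\|n^{-1}Q^n_{a,\lfloor t/\Delta\rfloor}-\beta_a\Delta\|_0\to0 .$$

*Proof.* **Step 1: consequences of (HT).** For a vector $m'$, let $\Gamma(m')$ be the cone of vectors $d$ such that
$$\sum_{a\sim i}d_a=0\ \text{ for all }i,\qquad\sum_{a\sim j}m_a'd_a\le0\ \text{ for all }j,\qquad d_a\ge0\ \text{ for nonbasic }a.$$
We have $\Gamma(m)=\{0\}$, since otherwise $\beta+\varepsilon d$ would be a second solution in (HT). By compactness of the unit sphere, $\Gamma(m')=\{0\}$ for all $m'$ near $m$.

We also recall why the basic activities form a forest. On a cycle of $2k$ basic activities, impose the constraints of $\Gamma(m)$ as equalities at every vertex except one pool. These $2k-1$ equations have a solution $d\ne0$. Then $d$ or $-d$ lies in $\Gamma(m)$, which is impossible.

**Step 2: a fluid limit.** Suppose the conclusion fails along a subsequence.

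In case (D), put $s_n=0$. In case (A), choose integers $T_n\to\infty$ with two properties. The average of $\mathbb E(|n^{-1}Q^n_{a,r}-\beta_a\Delta|\wedge1)$ over $r<T_n$ stays away from zero. The average of $\mathbb E|Y^n|$ over $[0,2T_n\Delta]$ stays bounded. Let $s_n$ be independent of the system and uniform on $\{0,\Delta,\dots,(T_n-1)\Delta\}$.

Move the time origin to $s_n$. By Lemma 1, the measures $n^{-1}dB^n$ are tight in the vague topology. Let $\bar B$ be a subsequential limit in law. In case (D) it is a measure on $[0,\infty)$. In case (A) it is a measure on $\mathbb R$, and its law is invariant under the shift by $\Delta$. It suffices to prove $\bar B=\beta\,dt$, which contradicts the choice of subsequence.

Divide (8) by $\sqrt n$. On bounded windows, $n^{-1/2}Y^n$ and $n^{-1/2}\zeta^n$ tend to zero in $L^1$. We may pass to the limit against test functions. In case (A), the tails of the convolutions are uniformly small by Lemma 1(a) and $\sum_k\phi(k)<\infty$.

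It follows that $K*(\bar B-\beta\,dt)$ has zero class coordinates and nonnegative pool coordinates. Applying $\partial_t+\theta_i$ to a class coordinate gives $\sum_{a\sim i}\bar B_a=\lambda_i\,dt$. Hence $\bar B_a=(\beta_a+d_a(t))\,dt$ with $d$ bounded, and
$$\sum_{a\sim i}d_a=0,\qquad\sum_{a\sim j}\bar G_a*d_a\le0,\qquad d_a\ge0\ \text{ for nonbasic }a. \tag{11}$$
Here $\bar G_a*d_a$ is the ordinary convolution of functions.

**Step 3: case (D).** Take Laplace transforms in (11). The transform of $d$ at $s>0$ lies in $\Gamma(m(s))$, where $m_a(s)=\int_0^\infty e^{-st}\bar G_a(t)\,dt$. Since $m(s)\to m$ as $s\to0$, the transform vanishes for all small $s$. By uniqueness of Laplace transforms, $d=0$.

**Step 4: case (A).** By (11) and shift invariance, $\mathbb E\int_0^\Delta d(t)\,dt$ lies in $\Gamma(m)$, so it is zero. A quantity of constant sign and zero mean vanishes. Hence $d_a=0$ for nonbasic $a$, and the pool inequalities in (11) are equalities.

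For each outcome, the activities with $d_a\ne0$ now form a forest. If this forest is nonempty, take a leaf and its edge $a$.

- If the leaf is a class, (11) gives $d_a=0$.
- If the leaf is a pool, then $\bar G_a*d_a=0$ on $\mathbb R$. The Fourier transform of $\bar G_a$ is $m_a$ at zero and $(1-\mathbb Ee^{-\mathrm i\omega v})/(\mathrm i\omega)$ elsewhere. It has no zeros, because $G_a$ is nonarithmetic. By Wiener's Tauberian theorem, the translates of $\bar G_a$ span a dense subspace of $L^1(\mathbb R)$. So again $d_a=0$.

Both alternatives are contradictions. Hence $d=0$. ∎

## 5. A coupling that the scheduler can compute

**Lemma 3.** *For each small $\Delta$ there are independent Gaussian vectors $\iota=(\iota_l)_{l\ge1}$ on the limit space, and an affine map $\zeta^\Delta$ from sequences to paths, with the following properties. The bound $\omega(\Delta)$ does not depend on the policies and tends to zero with $\Delta$.*

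*(a) The vector $\iota_l$ is $\mathcal F_{(l+1)\Delta}$-measurable. For $l\ge0$, the sequence $(\iota_{l'})_{l'>l}$ is independent of $\mathcal F_{l\Delta}\vee\sigma(\iota_1,\dots,\iota_l)$. Also $\|\zeta-\zeta^\Delta(\iota)\|\le\omega(\Delta)$.*

*(b) There is a rule that, under any policy, computes a vector $\eta_l^n$ from $\mathcal H_{(l+1)\Delta}$ and fresh random seeds. The sequence $\eta^n$ has exactly the law of $\iota$. For $l\ge0$, the sequence $(\eta^n_{l'})_{l'>l}$ is independent of $\mathcal H_{l\Delta}\vee\sigma(\eta_1^n,\dots,\eta_l^n)$. The policy itself may use $\eta_l^n$ from time $(l+1)\Delta$ on.*

*(c) If $\sup_n\langle|Y^n|\rangle<\infty$, then $\limsup_n\|\zeta^n-\zeta^\Delta(\eta^n)\|\le\omega(\Delta)$.*

*Proof.* We suppress the index $a$. Put $g_k=\bar G(k\Delta)$ and $g_k^0=\bar G^0(k\Delta)$, with the convention $0/0=0$. Take $\Delta$ small enough that $g_1>0$.

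**Step 1: innovations.** The vector $\iota_l$ has the following coordinates, for all classes and activities:
$$\hat A_i(l\Delta)-\hat A_i((l-1)\Delta),\qquad\qquad\xi^0(l\Delta)-\frac{g_l^0}{g_{l-1}^0}\,\xi^0((l-1)\Delta),$$
$$\iota_{r,k}=\mathbb W\Big(1\{r\Delta\le s<(r+1)\Delta\}\Big[1\{v>k\Delta\}-\frac{g_k}{g_{k-1}}1\{v>(k-1)\Delta\}\Big]\Big),$$
where $r\ge0$, $k\ge2$ and $r+k=l$.

The function defining $\iota_{r,k}$ is observable at $(l+1)\Delta$. Its bracket has mean zero and vanishes for $v\le(k-1)\Delta$. The bracket is therefore uncorrelated with every function of $v$ that is constant on $((k-1)\Delta,\infty)$. It follows that $\iota_{r,k}$ is uncorrelated with the other innovations, and with $\mathbb W(f)$ for every $f$ observable at $(l-1)\Delta$. The same computation applies to $\xi^0$. All these variables are jointly Gaussian, so the independence claims in (a) follow.

Define $\iota^n$ by the same formulas, using $\hat A^n$, $\xi^{0,n}$ and $\mathbb W^n$.

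**Step 2: reconstruction.** For $l=\lfloor t/\Delta\rfloor$, put
$$\hat A^\Delta(t)=\hat A(l\Delta),\qquad\xi^{0,\Delta}(t)=\xi^0(l\Delta),\qquad\xi^\Delta(t)=\sum_{r+k=l}\ \sum_{k'=2}^k\frac{g_k}{g_{k'}}\,\iota_{r,k'}.$$
These are linear functions of $\iota$. Substituting them in (1) defines $\zeta^\Delta(\iota)$.

The inner sum telescopes, and $\xi^\Delta(t)=\mathbb W(f_t^\Delta)$. Here, with $k=l-\lfloor s/\Delta\rfloor$,
$$f_t^\Delta(s,v)=1\{v>k\Delta\}-\frac{g_k}{g_1}1\{v>\Delta\}\quad\text{if }k\ge1,$$
and $f_t^\Delta=0$ otherwise. Since $|k\Delta-(t-s)|<\Delta$, for $s\le t$ we have $\operatorname{Var}(f_t-f_t^\Delta)(s,v)\le\chi(t-s)$, where
$$\chi(x)=2[\bar G(x-\Delta)-\bar G(x+\Delta)]+2G(\Delta)\bar G(x-\Delta).$$
In this formula $\bar G=1$ at negative arguments. Thus $\int_0^\infty\chi\le C(\Delta+G(\Delta))$.

Use (9), Fubini's theorem and $\mathbb EB^n(t)\le Cn(1+t)$. They give
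$$\|\xi^n-\mathbb W^n(f^\Delta_\cdot)\|_2^2\le C(\Delta+G(\Delta)).$$
The errors from $\hat A^n$ and $\xi^{0,n}$ are controlled by regularity and (3). Under the hypothesis of (c), Doob's inequality gives $\|\operatorname{osc}M^n\|_2^2\le Cn^{-1/2}\langle|Y^n|\rangle\to0$. Therefore
$$\limsup_n\|\zeta^n-\zeta^\Delta(\iota^n)\|_2^2\le C\big(\Delta+\max_aG_a(\Delta)\big). \tag{12}$$
The same bound holds for $\zeta-\zeta^\Delta(\iota)$. The right side tends to zero with $\Delta$.

The Gaussian vector $\zeta^\Delta(\iota)(t)$ has mean and variance bounded by $C_t$, uniformly in $\Delta$. This follows from (2) and $\operatorname{Var}\xi^\Delta(t)\le\beta\Delta\sum_{k\ge1}g_k\le\beta m$. For $M\ge1$ we have
$$\|f\|^p\le M^p\|f\|_0+M^{p-q}\|f\|_q^q. \tag{13}$$
Applying this to $\zeta-\zeta^\Delta(\iota)$ completes (a).

**Step 3: the rule.** Attach an independent uniform seed to each coordinate of each $\iota_l^n$. Let $\mathcal G_l$ be generated by:

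- the history $\mathcal H_{l\Delta}$;
- the seeds of levels at most $l$;
- the indicators $1\{v>k\Delta\}$ of the members of cohort $r$, for all $k\ge1$ with $r+k\le l$.

These indicators are known by time $(l+1)\Delta$, and $\iota_l^n$ is $\mathcal G_l$-measurable.

Let $r+k=l$ with $k\ge2$. Then $\mathcal G_{l-1}$ identifies the members of cohort $r$ with $v>(k-1)\Delta$. Call them *survivors*. At time $(l-1)\Delta$ every survivor is in service and has age at most $(k-1)\Delta$. By (N2), given $\mathcal G_{l-1}$, each survivor independently satisfies $v>k\Delta$ with probability $g_k/g_{k-1}$.

So $\sqrt n\,\iota^n_{r,k}$ is conditionally a centered binomial variable. The same holds for the initial customers. All coordinates of $\iota_l^n$ are conditionally independent. Their conditional laws depend only on the survivor counts and on the times since the last arrivals.

Take one coordinate $x$ of $\iota_l^n$. Let $F$ be its conditional distribution function and $U'$ its seed. Let $\Phi$ be the distribution function of the corresponding coordinate of $\iota_l$, which may be degenerate. Put
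$$U=F(x-)+U'\,(F(x)-F(x-)),$$
and let the corresponding coordinate of $\eta_l^n$ be $\Phi^{-1}(U)$.

Given $\mathcal G_{l-1}$, the variables $U$ are independent and uniform. Hence $\eta_l^n$ is $\mathcal G_l$-measurable, is independent of $\mathcal G_{l-1}$, and has the law of $\iota_l$. This proves (b). The argument allows the policy to use $\eta_l^n$ from time $(l+1)\Delta$, because $\iota_l^n$ has been determined by then.

**Step 4: closeness.** Fix $\Delta$. We claim that
$$\|\zeta^\Delta(\iota^n)-\zeta^\Delta(\eta^n)\|_0\to0. \tag{14}$$

We first truncate. In case (D), discard the times $t>T$. In case (A), discard at time $t$ the arrival increments and the cohorts older than $T$, and also the initial customers if $t>T$. By (9) and Lemma 1(a), the terms discarded in case (A) have $L^2(\mathbb P)$ norm at most
$$C_\Delta\Big[\sum_{k\Delta\ge T-\Delta}\bar F_i(k\Delta)+\Big(\sum_{k\Delta\ge T-\Delta}g_k\Big)^{1/2}+\bar G^0(T-\Delta)^{1/2}\Big].$$
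This holds for both sequences. In either case, the truncation error tends to zero as $T\to\infty$, uniformly in $n$.

What remains at time $t$ is a linear combination of boundedly many coordinates of $\iota^n-\eta^n$, with bounded coefficients. Their levels lie within a bounded distance of $t/\Delta$, and their indices $k$ are bounded. Each coordinate equals $F^{-1}(U)-\Phi^{-1}(U)$. Weak convergence implies almost everywhere convergence of quantile functions. So it suffices to show that the Lévy distance between $F$ and $\Phi$ tends to zero in $\|\cdot\|_0$.

- *Cohorts.* By (9), the number of survivors differs from $g_{k-1}Q_r^n$ by at most $(\mathbb EQ_r^n)^{1/2}$ in $L^2$. By Lemma 2, this number divided by $n$ tends to $g_{k-1}\beta\Delta$ in $\|\cdot\|_0$. The binomial central limit theorem then gives the law of $\iota_{r,k}$. This includes the case of zero variance.
- *Initial customers.* The same argument applies, using the law of large numbers.
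- *Arrivals.* The time to the next arrival has mean $O(1/n)$, uniformly in $l$. Hence the increment differs by $o(1)$ in probability from the increment over an interval of length $\Delta$ starting at that arrival. The latter is independent of $\mathcal G_{l-1}$ and obeys the renewal central limit theorem.

This proves (14). Part (c) follows from (12), (13), (14) and Lemma 1(a). ∎

The next lemma turns a control on either side into a function of the Gaussian sequence alone.

**Lemma 4.** *Let $\Delta\le h/3$. Let $(X,\tilde\zeta,\eta)$ be either $(X^n,\zeta^n,\eta^n)$ under a policy, or $(X,\zeta,\iota)$ under an admissible control. There are processes $R$, $\bar\zeta$ and $\bar u$, all measurable functions of $\eta$, such that:*

1. *$R=\mathsf S\bar\zeta+K*\bar u$ stays in $\mathcal C$, and $\langle L(R)\rangle\le\langle L(X)\rangle+Ch$;*
2. *$\|\bar\zeta-\zeta^\Delta(\eta)\|\le\|\tilde\zeta-\zeta^\Delta(\eta)\|$ and $\|\bar\zeta\|_q\le C$;*
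3. *$\bar u$ is tame, and its nonbasic coordinates are nonnegative;*
4. *$\bar u(t)$ depends only on those $\eta_l$ with $(l+1)\Delta\le t$.*

*Proof.* Take conditional expectations given $\eta$ in (6), choosing jointly measurable versions:
$$R=\mathbb E[\mathsf SX\mid\eta],\qquad\bar\zeta=\mathbb E[\tilde\zeta\mid\eta],\qquad\bar u=\mathbb E[u\mid\eta].$$
Properties 1–3 follow from (7) and Jensen's inequality. For tameness, note that $|u|\le h^{-1}\operatorname{osc}b$, and that $\|\operatorname{osc}b^n\|_q<\infty$ for each fixed $n$.

We have $u(t)=0$ for $t<h$. Otherwise $u(t)$ is known at time $t-h$. By the independence in Lemma 3, $\bar u(t)$ depends only on the levels $l\le\lceil(t-h)/\Delta\rceil$. These levels satisfy $(l+1)\Delta\le t$. ∎

These functions may be evaluated at any sequence with the law of $\iota$. Their joint law with $\zeta^\Delta$ is then unchanged.

## 6. The lower bound

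**Lemma 5.** *On the limit space, let $u$ be progressive and tame, with nonnegative nonbasic coordinates. Let $R$ take values in $\mathcal C$, and put $e=\zeta+K*u-R$. If $\|e^*\|_q<\infty$, then for $0<\varepsilon\le1$,*
$$V\le\langle L(R)\rangle+C\varepsilon(1+\|e^*\|/\varepsilon)^p .$$

*Proof.* Let $f$ be the distance to $\mathcal C$ from the continuous adapted process
$$\zeta+(1-\varepsilon)K*u=(1-\varepsilon)(R+e)+\varepsilon\zeta.$$
Then $f\le|e|+\varepsilon|\zeta|$. Define
$$w(t)=\sum_{k\ge0:\ k\delta\le t}\ \sup\{f(s):k\delta\le s\le t\wedge(k+1)\delta\}.$$
This process is adapted, càdlàg and nondecreasing. It satisfies
$$w(t)-w(t-\delta)\ge f(t),\qquad\operatorname{osc}w(t)\le C(f^*(t)+f^*(t-1)).$$
By (4), the control $b=(1-\varepsilon)\int_0^\cdot u-\kappa^{-1}\beta w$ is admissible. By (3), its state is $(1-\varepsilon)R+e'$ with $\|e'\|\le C(\varepsilon+\|e^*\|)$. Now apply (5). ∎

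Taking $u=0$ and $R=0$ shows that $V<\infty$.

We now prove $\liminf_nV^n\ge V$. It suffices to consider a subsequence of policies with bounded costs. Then $\sup_n\langle|Y^n|\rangle<\infty$.

Fix $\varepsilon\in(0,1)$. Choose $h\le\varepsilon$ so that the right side of (10) is at most $\varepsilon$. Then choose $\Delta\le h/3$ with $\omega(\Delta)\le\varepsilon h$.

Apply Lemma 4 to the $n$th policy, and evaluate the resulting functions at $\iota$. By Lemma 3(a), $\bar u$ is progressive on the limit space. The error $e=\zeta+K*\bar u-R$ equals $\zeta-\mathsf S\bar\zeta$, so $\|e^*\|_q<\infty$. By (7) and Lemma 3(a),(c), for large $n$,
$$\|e^*\|\le\varepsilon+2h^{-1}\big(\|\zeta-\zeta^\Delta(\iota)\|+\|\zeta^n-\zeta^\Delta(\eta^n)\|\big)\le6\varepsilon .$$
Lemma 5 gives $V\le\langle L(X^n)\rangle+C\varepsilon$. Since $\varepsilon$ is arbitrary, the lower bound follows.

## 7. The policies and the upper bound

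**Lemma 6.** *Consider a metered policy with $|u_a|\le M$ for all $a$. Let $f$ be the distance from $\zeta^n+K*u$ to $\mathcal C$. For $n\ge n_0(M)$,*
$$\|X^n-\zeta^n-K*u\|\le C\|f^*\|+Cn^{-1/2},$$
*where $C$ does not depend on $M$.*

*Proof.* Let $w(t)$ be $\sqrt n$ times the total pause time in $[0,t]$. Put $\beta'(t)=\beta+n^{-1/2}u(t)$. For large $n$ we have $\beta_a/2\le\beta_a'\le\beta_a+1$. Since $B_a^n$ is the integer part of the meter reading,
$$b^n(t)=\int_0^tu\,ds-\int_0^t\beta'\,dw+O(n^{-1/2}),$$
uniformly in $t$. By (8),
$$X^n=\zeta^n+K*u-K*(\beta'dw)+O(n^{-1/2}). \tag{15}$$

If the meters are paused at time $s$, some class or pool coordinate of $X^n(s)$ is at most $|\mathcal E|n^{-1/2}$. Apply (4) to that coordinate in (15). This gives
$$\kappa\,[w(s)-w(s-\delta)]\le f(s)+Cn^{-1/2}.$$
For arbitrary $t$, let $s$ approach the supremum of the pause times in $[t-\delta,t]$, if there are any. We obtain
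$$\kappa\,[w(t)-w(t-\delta)]\le f^*(t)+Cn^{-1/2}.$$
Hence $\|\operatorname{osc}w\|\le C\|f^*\|+Cn^{-1/2}$. The claim follows from (3) and (15). ∎

**Construction.** Fix $\varepsilon\in(0,1)$ and an admissible control of cost at most $V+\varepsilon$. Choose $h$ and $\Delta$ as in Section 6. Apply Lemma 4 to this control to obtain $R$, $\bar\zeta$ and $\bar u$. Let $\bar u^M$ be $\bar u$ with each coordinate truncated to $[-M,M]$. By tameness, we can choose $M$ so that $\|\bar u^M-\bar u\|\le\varepsilon$.

In the $n$th system, compute $\eta^n$ by the rule of Lemma 3(b). Run the metered policy with
$$u(t)=(1-\varepsilon)\,\bar u^M(t,\eta^n).$$
By property 4 of Lemma 4, each $\eta_l^n$ is available when it is needed. The policy is therefore well defined by recursion in time, and it is nonanticipating.

**Its cost.** We have $f\le|\zeta^n|+|K*u|$. Lemmas 1 and 6, with (3), show that $\|X^n\|$ is bounded in $n$. So Lemma 3(c) applies.

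Evaluate $R$, $\bar\zeta$ and $\bar u$ at $\eta^n$. Then $\zeta^n+K*u=(1-\varepsilon)R+e$, where
$$e=\varepsilon\zeta^n+(1-\varepsilon)\big[(\zeta^n-\mathsf S\zeta^n)+(\mathsf S\zeta^n-\mathsf S\bar\zeta)+K*(\bar u^M-\bar u)\big].$$
By Lemmas 3 and 4, $\limsup_n\|\zeta^n-\bar\zeta\|\le2\omega(\Delta)\le2\varepsilon h$. Together with (3), (7) and (10), this gives $\limsup_n\|e^*\|\le C\varepsilon$.

Since $(1-\varepsilon)R$ stays in $\mathcal C$, we have $f\le|e|$. Lemma 6 now gives $\limsup_n\|X^n-(1-\varepsilon)R\|\le C\varepsilon$. By (5),
$$\limsup_n\langle L(X^n)\rangle\le\langle L(R)\rangle+C\varepsilon\le V+C\varepsilon .$$
The constant does not depend on $\varepsilon$. This completes the proof of Theorem 1. ∎

## 8. Proof of Theorem 2

**(a)** Let $\mathcal B$ be the convex cone of $b\in\mathbb H^p$ whose nonbasic coordinates are nonnegative and nondecreasing. By (3), the map $b\mapsto K*db$ is bounded on $\mathbb H^p$. For $e\in\mathbb H^p$ define the convex function
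$$\mathcal V(e)=\inf\{\langle L(X)\rangle:\ X=\zeta+e+K*db\in\mathcal C\text{ a.e.},\ b\in\mathcal B\}.$$

*The value at zero.* Admissible controls lie in $\mathcal B$, so $\mathcal V(0)\le V$. Conversely, take a feasible $b\in\mathcal B$. Apply Lemma 5 with $u$ from (6) and $R=\mathsf SX$. The error is $\zeta-\mathsf S\zeta$. Letting $h\to0$ and then $\varepsilon\to0$ gives $V\le\langle L(X)\rangle$. Hence $\mathcal V(0)=V$.

*Continuity.* For $\phi=\bar F_i$ or $\phi=\bar G_a$, write $\phi*df=f-T_\phi f$. The convolution operator $T_\phi$ is positive and has norm less than 1 on $\mathbb H^p$. So $U_\phi=\sum_{k\ge0}T_\phi^k$ is bounded, and $U_\phi f\ge f$ for $f\ge0$. These operators commute.

Put $b_a=-U_{\bar F_i}U_{\bar G_a}|e|$ for each basic $a=(i,j)$, and $b_a=0$ otherwise. Every class and pool coordinate of $K*db$ is then at least $|e|$. So $e+K*db\in\mathcal C$. Adding $b$ to a fixed admissible control shows that $\mathcal V$ is bounded on bounded sets. It is therefore continuous, and it has a subgradient $\pi\in\mathbb H^{p'}$ at zero.

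*Duality.* For every $\mathcal C$-valued $X\in\mathbb H^p$ and every $b\in\mathcal B$, the subgradient inequality gives
$$\langle L(X)\rangle\ge V+\langle\pi\cdot(X-\zeta-K*db)\rangle .$$
Since $\mathcal B$ is a cone, this forces
$$\langle\pi\cdot K*db\rangle\ge0\qquad\text{for all }b\in\mathcal B. \tag{16}$$
Now take $b=0$ and optimize over $X$. The supremum may be taken inside the integral [24, Theorem 14.60]. This gives $V\le\langle\pi\cdot\zeta-L^\circ(\pi)\rangle$.

Conversely, let $\pi$ be any process in $\mathbb H^{p'}$ satisfying (16). Every admissible state then satisfies
$$\langle L(X)\rangle\ge\langle\pi\cdot X-L^\circ(\pi)\rangle\ge\langle\pi\cdot\zeta-L^\circ(\pi)\rangle .$$

Finally, by smoothing, the controls in $\mathcal B$ of the form $\int_0^\cdot u$ with $u\in\mathbb H^p$ are dense in $\mathcal B$. By Fubini's theorem, (16) is therefore equivalent to $\pi$ being a price system.

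**(b)** Here all activities are basic, so $\mathcal B=\mathbb H^1$. Write $P=-\pi_j$. We have $L^\circ(\pi)=0$ if $\pi_i\le c_i$ for all $i$, $P\ge0$, and the activity coordinates of $\pi$ vanish. Otherwise $L^\circ(\pi)=\infty$.

When $L^\circ(\pi)=0$, Fubini's theorem gives
$$\langle\pi\cdot K*db\rangle=\sum_i\langle b_i\,(-\pi_i+P+c_i-I_i)\rangle .$$
So (16) says that $\pi_i=P+c_i-I_i$. The constraint $\pi_i\le c_i$ becomes $P\le I_i$. The same use of Fubini's theorem gives $\langle\pi\cdot\zeta\rangle=\langle P\,\Xi\rangle$, which proves the formula for $V$.

For a maximizer and any admissible state, $V=\langle\pi\cdot\zeta\rangle=\langle\pi\cdot X\rangle$. Subtracting this from $\langle\sum_ic_iY_i\rangle$ gives the last identity. ∎

## 9. Proof of Theorem 3

Let $\mu_a=1/m_a$. As in [5], completions in activity $a$ are generated by a unit Poisson process $S_a$, run at $\mu_a$ times the current occupancy. A preemptive policy may move customers freely. Nonanticipation means that, given $\mathcal H_t$, the unused parts of the $S_a$ are independent unit Poisson processes. They are independent of the future arrivals, whose conditional law is as in (N2).

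**(a)** Since $V^n_{\rm pre}\le V^n$, only the lower bound is needed. We verify the inputs of Section 6 for preemptive policies of bounded cost.

*Dynamics and moments.* Let $B_a^n$ be the net number of entries into activity $a$. Let $-\sqrt n\,W_a^n$ be the compensated number of completions. Then (8) holds with $\xi_a^{0,n}+\xi_a^n$ replaced by $\bar G_a*dW_a^n$.

Completion rates are at most $Cn$, so $W_a^n$ is regular and $\|\operatorname{osc}b^n\|_q<\infty$. The population bound in Lemma 1 is unchanged. Hence $|\zeta^n(t)|_q\le C_t$.

In the limit, a covariance computation gives $\xi_a^0+\xi_a=\bar G_a*dW_a$. Here $W_a$ is an adapted Brownian motion with variance parameter $\beta_a$.

*Static allocation.* Repeat Step 2 of Lemma 2 for the measures whose densities are the occupancies divided by $n$. A limit has bounded densities $\beta_am_a+o_a(t)$. By (8), in the sense of distributions,
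$$\sum_{a\sim i}(\partial_t+\mu_a)o_a=0,\qquad\sum_{a\sim j}o_a\le0 .$$

In case (D), let $\tilde o_a$ be the Laplace transform of $o_a$. The vector $((s+\mu_a)\tilde o_a(s))_a$ lies in $\Gamma(m(s))$, so $o=0$.

In case (A), the vector $(\mu_a\mathbb E\int_0^\Delta o_a)_a$ lies in $\Gamma(m)$. So the pool inequalities are equalities, and we argue on the forest as before. At a pool leaf, $o_a=0$. At a class leaf, $o_a$ is a bounded solution of $(\partial_t+\mu_a)o_a=0$ on $\mathbb R$, so it is zero. Thus $o=0$ in both cases.

It follows that the time used by $S_a$ during a mesh interval, divided by $n$, tends to $\beta_a\Delta$ in $\|\cdot\|_0$.

*Coupling.* Let $\iota_l^n$ and $\iota_l$ be the increments of $(\hat A^n,W^n)$ and $(\hat A,W)$ over $((l-1)\Delta,l\Delta]$. Define $\zeta^\Delta$ from the corresponding step paths. Regularity and (3) give (12).

Up to an error that vanishes in $\|\cdot\|_0$, each $S_a$ may be run for exactly $n\beta_a\Delta$ time units in each interval. Hence the conditional law of $\iota_l^n$ given $\mathcal H_{(l-1)\Delta}$ approaches the law of $\iota_l$. More precisely, their transport distance for the cost $|x-x'|\wedge1$ tends to zero in $\|\cdot\|_0$.

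An optimal coupling can be chosen measurably in its marginals [25, Corollary 5.22]. Use it, with a fresh seed, to sample $\eta_l^n$ given $\iota_l^n$ and $\mathcal H_{(l-1)\Delta}$. Then $\eta^n$ has the law and the independence property stated in Lemma 3(b). The truncation in Step 4 of that lemma gives Lemma 3(c).

There are no nonbasic activities, so Lemma 4 and Section 6 do not need $B^n$ to be monotone. They give $\liminf_nV^n_{\rm pre}\ge V$.

**(b)** Take classes $1,2$, pools $A,B$ with $n$ servers each, and activities $1A$, $2A$, $2B$. Arrivals are Poisson with rate $n$ for each class. All service and abandonment rates equal 1. The scaled initial state is zero, and $L=|y_1|+|y_2|$. Condition (HT) holds, and $2A$ is nonbasic.

In the limit problem, put
$$H_1=Y_1+\Psi_{1A},\qquad H_2=Y_2+\Psi_{2A}+\Psi_{2B}.$$
All kernels equal $e^{-t}$, so $H_1$ and $H_2$ do not depend on the control. They are independent Ornstein–Uhlenbeck processes. In the queueing system, the class populations are independent $M/M/\infty$ queues, which converge to $H_1,H_2$ after centering and scaling.

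Let $\ell=\max(0,H_1,H_1+H_2)$. Consider the preemptive policy that gives class 1 priority in pool $A$ and lets class 2 overflow from $B$ to $A$. Its scaled total queue is this same function of the scaled populations. The central limit theorem and the bounded variances give $\limsup_nV^n_{\rm pre}\le\langle\ell\rangle$. In case (A), we apply it to the stationary Poisson laws.

Now take any admissible control, and write $\Psi=\Psi_{2A}$. Since $b_{2A}$ is nondecreasing, $\Psi\ge0$ and $\Psi(t+1)\ge e^{-1}\Psi(t)$. The state constraints give
$$Y_1\ge(H_1+\Psi)^+,\qquad Y_2\ge(H_2-\Psi)^+.$$
So the excess cost $D=Y_1+Y_2-\ell$ is nonnegative. Consider the event
$$\{H_1(t)\le-2,\quad1\le H_2(t)\le2,\quad H_1(t+1)\ge0,\quad H_2(t+1)\le0\}.$$
On this event,
$$D(t)+D(t+1)\ge(1-\Psi(t))^++e^{-1}\Psi(t)\ge e^{-1}.$$
The event does not depend on the control, and its probability is bounded below for $t\ge1$. Hence $V>\langle\ell\rangle$. ∎
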